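\documentclass{amsart}
\usepackage{latexsym,amssymb}
\def\proof{\noindent{\sc Proof. }}
\def\EOP{\hfill$\Box$\medskip}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{qn}{Question}[section]
\newtheorem{examp}{Example}[section]
\newtheorem{rk}{Remark}[section]

\begin{document}
\title{Nearly polynomial bounds on M\"obius functions of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the M\"obius function of any lattice with $n$ elements is at most
$n^{(\log\log\log n)^{1+o(1)}}$ in absolute value. No gradedness or shellability is
assumed. The bound follows from a stability theorem for M\"obius inversion: real
weights on any $n$ sets are at most this large whenever, for every set $S$, the total
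weight of the sets containing $S$ lies between $-1$ and $1$. The same bound holds for
the coefficients of a bounded multilinear polynomial with $n$ monomials, and for the
total weight of a suitable inclusion-exclusion formula for a Venn diagram with $n$
regions. Whether the exponent can be made constant remains open.

On average it can. We show that the nonzero values $|\mu(x,\hat{1})|$ in a lattice have
geometric mean at most $n^{1/2}$, and that this exponent is best possible.
\end{abstract}

\maketitle

\section{Introduction}

We first recall the quantity to be estimated. Let $P$ be a finite poset with least
element $\hat{0}$ and greatest element $\hat{1}$. Its {\bf M\"obius function} is
determined by requiring $\sum_{x\le z\le y}\mu(z,y)$ to be $1$ for $x=y$ and $0$ for
$x<y$. The number $\mu(\hat{0},\hat{1})$ is the reduced Euler characteristic of the
{\bf order complex} $\Delta(P)$, whose faces are the chains of
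$P\setminus\{\hat{0},\hat{1}\}$. It is therefore a signed count of the critical cells of
any discrete Morse function on $\Delta(P)$ in the sense of Forman [Fo]. Babson and Hersh
[BH] obtained such a function from each lexicographic order on maximal chains, and with
it a formula for $\mu$ that is valid whether or not $P$ is shellable.

Formulas of this kind do not reveal how large the answer can be. For posets in general
this was settled by Ziegler [Zi]. The maximum is exponential: stacking $t$ antichains of
size five between $\hat{0}$ and $\hat{1}$ gives $|\mu(\hat{0},\hat{1})|=4^t$. However,
many posets of interest, such as those of intersections in an arrangement or of subgroups
of a group, are {\bf lattices}, meaning that any two elements have a join $x\vee y$ and a
meet $x\wedge y$. The corresponding problem for lattices is posed in the exercises to
Chapter 3 of [St] and is studied in [Zi, Section 5]. The best known examples are much
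smaller than those for posets.

\begin{examp}\label{subspaces}
\rm
Fix $d$ and let $q$ be a large prime power. The lattice of subspaces of
$\mathbb{F}_q^{2d}$ has $n=(1+o(1))q^{d^2}$ elements, almost all of dimension $d$. A
subspace $x$ of codimension $c$ has $|\mu(x,\hat{1})|=q^{c(c-1)/2}$. In particular
$|\mu(\hat{0},\hat{1})|=n^{2-1/d+o(1)}$.
\end{examp}

\begin{qn}\label{mainq}
Is the M\"obius function of a lattice bounded by a polynomial in the number of its
elements?
\end{qn}

We do not settle this question, but we obtain a bound whose exponent grows very slowly.
Throughout, $\log$ has base 2 and $\ln$ is the natural logarithm. For $n\ge 2$, let
$m=m(n)$ be the least positive integer with $2^{2^m}\ge 2\log n$, and let
$$\kappa(n)=m\log(2m).$$
Thus $\kappa(n)$ is asymptotic to $\log\log\log n\cdot\log\log\log\log n$.

\begin{thm}\label{latticethm}
There is an absolute constant $C$ such that $|\mu(x,y)|\le n^{C\kappa(n)}$ for all
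$x\le y$ in any lattice with $n\ge 2$ elements.
\end{thm}

The proof repeatedly alters the function $\mu(\cdot,y)$, so it is carried out for
arbitrary weights on an arbitrary family of sets.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\F$ be a nonempty
family of at most $n$ subsets of a finite set $E$, where $n\ge 2$. Then every
$f:\F\to\mathbb{R}$ satisfies
$$\max_{z\in\F}|f(z)|\le n^{C\kappa(n)}\,
\max_{S\subseteq E}\Big|\sum_{z\in\F,\ z\supseteq S}f(z)\Big| .$$
\end{thm}

This inequality has arisen elsewhere in other guises. The partial identification method
of Wigderson and Yehudayoff [WY] yields it with the factor $n^{O(\log n)}$, and we know of
no better published bound, even for lattices. Goaoc, Matou\v{s}ek, Pat\'ak, Safernov\'a
and Tancer [GMPST] studied the dual problem of finding short inclusion-exclusion formulas.
Knop, Lovett, McGuire and Yuan [KLMY, Conjecture 6.5] conjectured a polynomial bound for
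the coefficients of Boolean functions. We return to these two problems in Section 4. For
the related but different problem of recovering a distribution on $n$ strings from noisy
samples, see Lovett and Zhang [LZ] and De, Saks and Tang [DST].

Section 2 gives two constructions. The first replaces the ground set by one whose size is
roughly the square root of the original. It branches on whether an element is frequent or
rare, a device familiar from the work of Fredman and Khachiyan [FK]. About $\log\log n$
applications are needed, and we cannot afford to pay for each one separately. The second
construction is a regularized Gram-Schmidt process, which keeps track of many
modifications of $f$ at once without counting any member of $\F$ too heavily. It is
phrased in terms of a version of the Christoffel function of a measure (see [Ne]).

Sections 3 and 4 draw consequences from Theorem \ref{main}, and Section 3 also gives the
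sharp bound on the geometric mean. Theorem \ref{main} is proved in Section 5. The main
point there is that the two constructions may be nested, with each new level of
orthogonalization paying for twice as many square roots as the level inside it.

\section{Functions of small cost}

Fix $n\ge 2$ and write $\nu=\log n$. A {\bf family} will mean a nonempty collection $\F$
of at most $n$ subsets of a finite {\bf ground set} $E$. For $S,P\subseteq E$, let
$\chi_S(z)$ be $1$ if $S\subseteq z$ and $0$ otherwise, and let
$N_P=\prod_{e\in P}(1-\chi_{\{e\}})$, the indicator of the condition $z\cap P=\emptyset$.
The indicator of a single set $x$ is $\chi_xN_{E\setminus x}$, so the functions $\chi_S$
span $\mathbb{R}^{\F}$.

\begin{defn}
The {\bf cost} $\|u\|$ of $u:\F\to\mathbb{R}$ is the minimum of $\sum_S|c_S|$ over all
expressions $u=\sum_Sc_S\chi_S$ valid on $\F$. For $g:\F\to\mathbb{R}$, let
$$\|g\|_*=\max_{S\subseteq E}\Big|\sum_{z\in\F}g(z)\chi_S(z)\Big| .$$
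The {\bf amplification} of a nonzero $g$ is $\amp(g)=\log(\|g\|_\infty/\|g\|_*)$.
\end{defn}

Here and below, $\|g\|_\theta$ for $1\le\theta\le\infty$ is the usual norm with respect to
counting measure. Theorem \ref{main} asserts that $\amp(f)=O(\kappa(n)\nu)$. Since
$\chi_S\chi_T=\chi_{S\cup T}$, and since $\chi_xN_{E\setminus x}$ has cost at most
$2^{|E|}$, we have
\begin{equation}\label{basic}
\|uv\|\le\|u\|\,\|v\|,\qquad \|gu\|_*\le\|g\|_*\|u\|,\qquad \amp(g)\le|E| .
\end{equation}

For $P\subseteq E$, the {\bf trace} of $\F$ is the family $\F^P=\{z\cap P: z\in\F\}$ with
ground set $P$, and the trace of $g$ is the function
$$g^P(y)=\sum_{z\cap P=y}g(z)$$
on $\F^P$. Clearly $\|g^P\|_*\le\|g\|_*$. A function $w$ on $\F^P$ may be regarded as the
function $z\mapsto w(z\cap P)$ on $\F$, and this does not increase its cost.

In view of (\ref{basic}), we would like to pass to a trace on a small set without losing
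all the large values of $g$. We will use the following expansion.

\begin{prop}\label{expand}
Let $0<\delta<1$, let $A\subseteq E$, and let $\G$ be any collection of subsets of $E$.
There is a list of pairs $(S,P)$ of subsets of $A$, with no $S$ repeated, such that
$$N_A=\sum_{(S,P)}(-1)^{|S|}\chi_SN_P\quad\text{on }\G,$$
and such that each pair satisfies $\delta^{|S|}(1-\delta)^{|P|}|\G|\ge 1$.
\end{prop}

\proof
Use the empty list if $\G$ is empty. If $\G$ is nonempty and $A$ is empty, use the single
pair $(\emptyset,\emptyset)$. Otherwise choose $e\in A$, put $A'=A\setminus\{e\}$, and
argue by induction on $|A|$.

Suppose $e$ lies in at least $\delta|\G|$ members of $\G$. Take the list for $A'$ and the
members of $\G$ which avoid $e$, and add $e$ to each $P$. The identity holds on the
members avoiding $e$, and both sides vanish on the others.

Suppose $e$ lies in fewer than $\delta|\G|$ members. Write
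$N_A=N_{A'}-\chi_{\{e\}}N_{A'}$. For the first term take the list for $A'$ and $\G$. For
the second take the list for $A'$ and the members containing $e$, and add $e$ to each $S$.
In both cases the required inequalities are inherited.
\EOP

\begin{thm}\label{shrink}
Suppose $\|g\|_\infty=1$, and let $W=\sum_z|g(z)|^{1/8}$. Then there are $S,P\subseteq E$
with
$$|P|\le\sqrt{\nu|E|}\qquad\text{and}\qquad\|(g\chi_S)^P\|_\infty\ge(2W)^{-6}.$$
\end{thm}

\proof
If $|E|\le\nu$, take $S=\emptyset$ and $P=E$. Otherwise choose $x$ with $|g(x)|=1$, and
let
$$\G=\{z:|g(z)|\ge(2W)^{-8}\},\qquad N=\max(2,|\G|).$$
Then $N\le n$ and $N\le 2W^2$. Apply Proposition \ref{expand} with $A=E\setminus x$ and
$\delta=\sqrt{(\ln N)/|E|}<1$. Every pair has $|P|\le(\ln N)/\delta\le\sqrt{\nu|E|}$.
Every pair also has $N\delta^{|S|}\ge 1$, so the number of pairs is at most
$$\sum_{S\subseteq E}(N\delta^{|S|})^2=N^2(1+\delta^2)^{|E|}\le N^3\le 8W^6 .$$

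Let $u=\sum(-1)^{|S|}\chi_{S\cup x}N_P$, summed over the list. On $\G$ this is the
indicator of $x$, and $|u|\le 8W^6$ everywhere. The members outside $\G$ satisfy
$\sum_{z\notin\G}|g(z)|\le(2W)^{-7}W$, so they contribute at most $1/16$ in absolute value
to $\sum_zg(z)u(z)$. Hence $|\sum_zg(z)u(z)|\ge 1/2$, and some pair has
$$\Big|\sum_zg(z)\chi_{S\cup x}(z)N_P(z)\Big|\ge\frac{1}{16W^6}.$$
The sum on the left is the value of $(g\chi_{S\cup x})^P$ at the empty set.
\EOP

Now we turn to the second construction. A {\bf measure} will mean a nonnegative function
$\pi$ on $\F$ with $\sum_z\pi(z)\le 1$.

\begin{defn}
Let $s\ge 0$ be an integer. A function $u$ is a {\bf $(\pi,s)$-test} if
$\sum_z\pi(z)u(z)^2\le 1$ and $\|u\|\le 2^s$. We write $K_{\pi,s}(z)$ for the maximum of
$u(z)^2$ over all $(\pi,s)$-tests $u$.
\end{defn}

The maximum exists by compactness and is nondecreasing in $s$. It is at least $1$, because
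the constant function $1$ is a test, and it is at most $1/\pi(z)$ when $\pi(z)>0$.

\begin{thm}\label{orth}
Let $Y\subseteq\F$, and let $d\ge 0$ be an integer with $|Y|\le 4^d$. There are
$(\pi,s+d)$-tests $v_y$, one for each $y\in Y$, such that
$$v_y(y)^2\ge\tfrac12K_{\pi,s}(y)\quad(y\in Y),\qquad
\sum_{y\in Y}v_y(z)^2\le K_{\pi,s+d}(z)\quad(z\in\F).$$
\end{thm}

\proof
For each $y\in Y$ take a test attaining $K_{\pi,s}(y)$ and multiply it by $\chi_y$. The
result $w_y$ is again a $(\pi,s)$-test attaining $K_{\pi,s}(y)$, and it vanishes on every
set not containing $y$. For $\xi\in\mathbb{R}^Y$ put $T\xi=\sum_y\xi(y)w_y$, and give
$\mathbb{R}^Y$ the inner product
$$(\xi,\xi')=\sum_{y\in Y}\xi(y)\xi'(y)+\sum_{z\in\F}\pi(z)\,T\xi(z)\,T\xi'(z).$$
If $\xi$ is a unit vector, then $\sum_y|\xi(y)|\le\sqrt{|Y|}\le 2^d$, so $T\xi$ is a
$(\pi,s+d)$-test.

List $Y$ in order of nonincreasing cardinality, and apply the Gram-Schmidt process to the
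standard basis $\{e_y\}$ in this order. Call the resulting orthonormal basis $\{\xi_y\}$,
and set $v_y=T\xi_y$. Since $(e_y,e_y)\le 2$, the coefficient of $e_y$ in $\xi_y$ is at
least $1/\sqrt2$. Any $y'$ listed before $y$ is not a subset of $y$, so $w_{y'}(y)=0$.
This proves the first inequality.

For the second, fix $z$ and let $\rho^2=\sum_yv_y(z)^2$, where we may assume $\rho>0$. Then
$\xi=\rho^{-1}\sum_yv_y(z)\xi_y$ is a unit vector, and the test $T\xi$ takes the value
$\rho$ at $z$.
\EOP

\section{M\"obius functions}

Let us check that Theorem \ref{main} implies Theorem \ref{latticethm}. Fix an element $y$
of a lattice $L$ with $n$ elements. Identify each $z\le y$ with the set
$\{w\in L:w\le z\}$, and give it the weight $f(z)=\mu(z,y)$. This set contains
$S\subseteq L$ exactly when $z$ lies above the join of $S$. Hence
$$\sum_{z\supseteq S}f(z)=\sum_{\bigvee S\le z\le y}\mu(z,y)\in\{0,1\},$$
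and Theorem \ref{main} gives $|\mu(z,y)|\le n^{C\kappa(n)}$ for every $z\le y$.

For typical $z$ one can say much more. The next result does not depend on Theorem
\ref{main}. It combines a determinant evaluation of Lindstr\"om [Li] and Wilf [Wi] with
Hadamard's inequality.

\begin{thm}\label{typical}
Let $L$ be a finite lattice, let $X=\{x\in L:\mu(x,\hat{1})\ne 0\}$, and let $k=|X|$. Then
$$\Big(\prod_{x\in X}|\mu(x,\hat{1})|\Big)^{1/k}\le\sqrt{k}.$$
The exponent $1/2$ cannot be replaced by a smaller constant.
\end{thm}

\proof
Consider the following matrices with rows and columns indexed by $X$. Let $Z$ have entry
$1$ where $x\le z$ and $0$ elsewhere, and let $D$ be diagonal with entries
$\mu(z,\hat{1})$. The $(x,y)$ entry of $ZDZ^{T}$ is $\sum_{z\ge x\vee y}\mu(z,\hat{1})$,
which is $0$ or $1$. By Hadamard's inequality $|\det(ZDZ^T)|\le k^{k/2}$. On the other
hand $\det Z=1$, because $Z$ is unitriangular with respect to any linear extension. Thus
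$|\det D|\le k^{k/2}$. In Example \ref{subspaces} we have $k=n$, and the geometric mean is
$n^{1/2-1/(2d)+o(1)}$.
\EOP

Every factor in the product is a positive integer, so we deduce:

\begin{cor}
Let $t>0$. In a lattice with $n\ge 2$ elements, at most $n/(2t)$ elements $x$ satisfy
$|\mu(x,\hat{1})|\ge n^t$.
\end{cor}

\section{Relation to shellability and to inclusion-exclusion}

As in [BH], we count the empty face as a cell, so that the alternating sum of the Morse
numbers of $\Delta(L)$ is $\mu(\hat{0},\hat{1})$. Theorem \ref{latticethm} then has the
following consequence.

\begin{cor}
Let $L$ be a lattice with $n\ge 2$ elements. For any discrete Morse function on
$\Delta(L)$, the numbers of even-dimensional and odd-dimensional critical cells differ by
at most $n^{C\kappa(n)}$. In particular, if all critical cells have the same dimension,
then there are at most $n^{C\kappa(n)}$ of them.
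\end{cor}

The last hypothesis holds for the Morse function coming from a shelling of a graded
lattice [BH, Section 4]. It also holds whenever cancellation along gradient paths leaves
critical cells in only one dimension, whether or not $L$ is Cohen-Macaulay.

\begin{rk}
Our argument works with signed sums. It does not bound the individual Betti numbers of a
lattice having homology in both even and odd dimensions.
\end{rk}

Next consider finitely many sets $A_e$, $e\in E$. The {\bf regions} of their Venn diagram
are the nonempty classes into which $\bigcup_eA_e$ is divided according to the set of
indices $e$ with $A_e$ containing a given point. For $n$ regions, [GMPST] gives an
inclusion-exclusion formula with $n^{O(\log^2|E|)}$ terms and coefficients $\pm1$. It also
shows that total weight $n^{2-\epsilon}$ may be necessary. Allowing real coefficients, we
obtain the following.

\begin{cor}
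If the Venn diagram has $n\ge 2$ regions, then there are real numbers $c_S$, at most $n$
of them nonzero, such that $\sum_S|c_S|\le n^{O(\kappa(n))}$ and
$$\mathbf{1}_{\bigcup_eA_e}=\sum_{\emptyset\ne S\subseteq E}c_S\,
\mathbf{1}_{\bigcap_{e\in S}A_e}.$$
\end{cor}

\proof
Let $\F$ consist of $\emptyset$ and the $n$ index sets of the regions. The unit ball of
the cost norm is the convex hull of the functions $\pm\chi_S$, so $\|\cdot\|$ and
$\|\cdot\|_*$ are dual norms. By Theorem \ref{main}, applied with $n+1$ in place of $n$,
the indicator of $\emptyset$ has cost $n^{O(\kappa(n))}$. So does the indicator $u$ of
$\F\setminus\{\emptyset\}$. Choose a cheapest expression $u=\sum c_S\chi_S$ in which the
functions used are linearly independent, as we may by taking a basic solution of the
linear program. Evaluating at $\emptyset$ gives $c_\emptyset=0$. The remaining functions
all vanish at $\emptyset$, so there are at most $n$ of them.
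\EOP

For a Boolean function of $N$ variables whose multilinear polynomial has $n$ monomials,
[KLMY, Claim 6.4] bounds the sum of the absolute values of the coefficients by
$N^{O(\log^5n)}$. The conjectured bound is $n^{O(1)}$.

\begin{cor}
If a real multilinear polynomial with $n\ge 2$ monomials takes values in $[-1,1]$ on
$\{0,1\}^E$, then the absolute values of its coefficients sum to at most
$n^{1+C\kappa(n)}$.
\end{cor}

\proof
Give the set $E\setminus T$ the coefficient of $\prod_{e\in T}x_e$ as its weight, for each
monomial that occurs. The total weight of the sets containing $S$ is the value of the
polynomial at the point whose zero coordinates are those in $S$. Now apply Theorem
\ref{main}.
\EOP

\section{On the stability of M\"obius inversion}

This section proves Theorem \ref{main}. We will show that a function with large
amplification has many values that are not far below its maximum. To measure this, for a
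positive integer $k$ and a nonzero $f$, put
$$W_k(f)=\sum_{z\in\F}\big(|f(z)|/\|f\|_\infty\big)^{1/k},$$
so that $1\le W_k(f)\le n$.

\begin{defn}
A triple $(k,r,A)$ is a {\bf bound} if every nonzero function $f$ on every family with at
most $n$ members satisfies
$$\amp(f)\le A+rk\log W_k(f).$$
\end{defn}

It suffices to find a bound with $A=O(\nu)$ and $rk=O(\kappa(n))$. The steps are as
follows.

\begin{enumerate}
\item
Equip a function with several measures, forming a {\bf system}. Define a statistic called
its {\bf growth}, and control how the growth changes when we multiply by tests and take
traces.
\item
Use Theorem \ref{orth} to show that, by {\bf giving up one measure}, we can make the
growth much smaller.
\item
Deduce that $i$ measures pay for {\bf $2^i$ applications} of Theorem \ref{shrink}.
\item
Take $i=m$ to obtain a {\bf first bound}, with $k=O(m)$ and $r=O(m^4)$.
\item
Use step 2 again to {\bf take square roots} of $r$, roughly doubling $k$ each time, until
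$r$ is a constant.
\end{enumerate}

\subsection{Systems and their growth}

Fix an integer $\ell\ge 2$ and put $p=2/\ell$.

\begin{defn}
A {\bf system} $\sigma$ of order $i\ge 0$ consists of a family $\F$, a nonzero function
$g$ on $\F$, and measures $\pi_1,\dots,\pi_i$ which are positive wherever $g$ is nonzero.
Its {\bf value} is $\val(\sigma)=\|g\|_\infty^p$. For $i\ge 1$, we write $\sigma^-$ for
the system of order $i-1$ obtained by forgetting $\pi_i$.
\end{defn}

For each integer $s\ge 0$, let
$$a_s(z)=|g(z)|^p\prod_{j=1}^iK_{\pi_j,s}(z).$$
Call a pair $(\theta,\lambda)$ {\bf admissible} if $1\le\theta\le 2$, $p\theta\le 1$ and
$\lambda>0$. For such a pair define
$$\Psi_{\theta,\lambda}(\sigma)=\max_{s\ge 0}2^{-\lambda s}\|a_s\|_\theta,\qquad
h_{\theta,\lambda}(\sigma)=\log\frac{\Psi_{\theta,\lambda}(\sigma)}{\val(\sigma)}.$$
The maximum exists because $a_s$ is bounded independently of $s$. We call
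$h_{\theta,\lambda}(\sigma)$ the {\bf growth} of $\sigma$. It is nonnegative, since
$a_0\ge|g|^p$.

\begin{defn}
Let $u_j$ be a $(\pi_j,s)$-test for each $1\le j\le i$, and let $S,P\subseteq E$. Put
$$g'=\Big(g\,\chi_S\prod_ju_j^{\ell}\Big)^P,\qquad \pi'_j=(\pi_ju_j^2)^P .$$
If $g'\ne 0$, the system $\sigma'=(\F^P,g',\pi'_1,\dots,\pi'_i)$ is a {\bf descendant} of
$\sigma$ with {\bf price} $s$. Its {\bf $\lambda$-loss} is
$\lambda s+\log\big(\val(\sigma)/\val(\sigma')\big)$.
\end{defn}

This is indeed a system. Each $\pi'_j$ has total mass at most one. If $g'(y)\ne 0$, then
$g$ and all the $u_j$ are nonzero at some $z$ with $z\cap P=y$, so $\pi'_j(y)>0$.

If $w$ is a $(\pi'_j,t)$-test on $\F^P$, then $u_jw$ is a $(\pi_j,s+t)$-test on $\F$. It
follows that a descendant of a descendant is a descendant, and that prices and losses add.
It also follows that
\begin{equation}\label{kernel}
u_j(z)^2K_{\pi'_j,t}(z\cap P)\le K_{\pi_j,s+t}(z)\qquad(z\in\F).
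\end{equation}
Note too that every descendant of $\sigma^-$ has the form $(\sigma')^-$ for a descendant
$\sigma'$ of $\sigma$ with the same price and value: take $u_i=1$.

\begin{prop}\label{monotone}
If $(\theta,\lambda)$ is admissible and $\sigma'$ is a descendant of $\sigma$ with
$\lambda$-loss $\Lambda$, then
$h_{\theta,\lambda}(\sigma')\le h_{\theta,\lambda}(\sigma)+\Lambda$.
\end{prop}

\proof
Since $p\theta\le 1$ and $p\ell=2$, we have
$$|g'(y)|^{p\theta}\le\sum_{z\cap P=y}\Big(|g(z)|^p\prod_ju_j(z)^2\Big)^\theta .$$
Together with (\ref{kernel}) this gives $\|a'_t\|_\theta\le\|a_{s+t}\|_\theta$ for all
$t$, where $a'_t$ is formed from $\sigma'$. Hence
$\Psi_{\theta,\lambda}(\sigma')\le 2^{\lambda s}\Psi_{\theta,\lambda}(\sigma)$.
\EOP

\subsection{Giving up one measure}

In the next theorem $\lambda$ should be thought of as small. The loss is then comparable
to the original growth, while the new growth is only a small fraction of it.

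\begin{thm}\label{reduce}
Let $\sigma$ have order $i\ge 1$. Let $(\theta,\lambda)$ and $(\phi,\lambda+\eta)$ be
admissible, where $\phi\ge\theta+\epsilon$ and $\epsilon,\lambda,\eta\in(0,1]$. Suppose
$h_{\theta,\lambda}(\sigma)\le h$, and put $D=(2h+1)/\epsilon$. Then $\sigma$ has a
descendant $\sigma'$ on the same ground set, with $\lambda$-loss at most $5D$, such that
$$h_{\phi,\lambda+\eta}\big((\sigma')^-\big)\le 3\lambda D+3+\log(1/\eta).$$
\end{thm}

\proof
Rescale $g$ so that $\val(\sigma)=1$. Let $M=\Psi_{\phi,\lambda}(\sigma)\ge 1$, and choose
$s$ so that $b=2^{-\lambda s}a_s$ has $\|b\|_\phi=M$. By hypothesis
$\sum_zb(z)^\theta\le 2^{2h}$. Let $Y=\{y:b(y)\ge 2^{-D}\}$. Then
$$|Y|\le 2^{2h+2D}\le 2^{3D},\qquad
\sum_{z\notin Y}b(z)^\phi\le 2^{-\epsilon D}2^{2h}=\tfrac12 .$$
The second inequality shows that $\sum_{y\in Y}b(y)^\phi\ge M^\phi/2$.

Put $d=\lceil 3D/2\rceil\le 3D$, and let $v_y$ $(y\in Y)$ be the $(\pi_i,s+d)$-tests
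supplied by Theorem \ref{orth}. For $j<i$ let $u_{y,j}$ be a $(\pi_j,s)$-test attaining
$K_{\pi_j,s}(y)$. The tests $u_{y,1},\dots,u_{y,i-1},v_y$, with $S=\emptyset$ and $P=E$,
define a descendant $\sigma_y$ with price $s+d$. Evaluating its function at $y$ gives
$$\val(\sigma_y)\ge a_s(y)/2=2^{\lambda s-1}b(y)>0 .$$
So each $\sigma_y$ has $\lambda$-loss at most $\lambda d+1+D\le 5D$, and
\begin{equation}\label{lower}
\sum_{y\in Y}\val(\sigma_y)^\phi\ge\tfrac12\big(2^{\lambda s-1}M\big)^\phi .
\end{equation}

It remains to show that one of the systems $\sigma_y^-$ has small growth. Let $a^y_t$ be
formed from $\sigma_y^-$. By (\ref{kernel}),
$$a^y_t(z)\le|g(z)|^p\,v_y(z)^2\prod_{j<i}K_{\pi_j,s+d+t}(z).$$
Since $\phi\ge 1$, Theorem \ref{orth} gives
$\sum_y|v_y(z)|^{2\phi}\le K_{\pi_i,s+d+t}(z)^\phi$. Therefore
$$\sum_{y\in Y}\|a^y_t\|_\phi^\phi\le\|a_{s+d+t}\|_\phi^\phi
\le\big(2^{\lambda(s+d+t)}M\big)^\phi .$$
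Bound the maximum over $t$ in the definition of $\Psi^\phi$ by a sum over $t$, and use
$\sum_{t\ge 0}2^{-\eta t}\le 2/\eta$. This yields
\begin{equation}\label{upper}
\sum_{y\in Y}\Psi_{\phi,\lambda+\eta}(\sigma_y^-)^\phi
\le\frac{2}{\eta}\big(2^{\lambda(s+d)}M\big)^\phi .
\end{equation}
Comparing (\ref{lower}) with (\ref{upper}), we find $y\in Y$ with
$$\Psi_{\phi,\lambda+\eta}(\sigma_y^-)\le(4/\eta)^{1/\phi}\,2^{\lambda d+1}\val(\sigma_y).$$
Take $\sigma'=\sigma_y$.
\EOP

\subsection{Shrinking the ground set many times}

In this subsection let $\ell=32$, so that $p=1/16$. With $m=m(n)$, put
$$B=11m,\qquad \gamma=\frac{1}{24B^2},\qquad \theta_i=2-\frac{i}{m},\qquad
\lambda_i=\gamma\theta_i\qquad(0\le i\le m).$$
The pairs $(\theta_i,\lambda_i)$ are admissible, and we abbreviate
$h_{\theta_i,\lambda_i}$ to $h_i$. Define $A_0=1$ and $A_i=2BA_{i-1}+3B^3$. Since
$A_i+2B^2\le 2B(A_{i-1}+2B^2)$, we have $A_m\le(2B)^{m+2}$.

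The essential feature of the next statement is that the coefficient $B$ does not depend on
$i$.

\begin{thm}\label{nest}
Let $0\le i\le m$, and let $\sigma$ be a system of order $i$ with ground set $E$. Then
$\sigma$ has a descendant whose $\lambda_i$-loss is at most $Bh_i(\sigma)+A_i$ and whose
ground set $P$ satisfies
$$|P|/\nu\le(|E|/\nu)^{2^{-2^i}} .$$
\end{thm}

\proof
First let $i=0$, and rescale so that $\|g\|_\infty=1$. Then $h_0(\sigma)=\frac12\log W$,
with $W$ as in Theorem \ref{shrink}. That theorem provides a descendant on a suitable
ground set, with price $0$ and loss at most $\frac{6}{16}\log(2W)\le h_0(\sigma)+1$.

Now let $i\ge 1$ and $h=h_i(\sigma)$. Apply Theorem \ref{reduce} to the pairs
$(\theta_i,\lambda_i)$ and $(\theta_{i-1},\lambda_{i-1})$, with $\epsilon=1/m$ and
$\eta=\gamma/m$. Here $D=m(2h+1)$, and $\log(1/\eta)\le\log(3B^3)\le B+1$ because
$B\ge 11$. We obtain a descendant $\sigma'$ with $\lambda_i$-loss at most $10mh+5m$, for
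which
$$h':=h_{i-1}\big((\sigma')^-\big)\le 6\gamma m(2h+1)+B+4 .$$

Apply the inductive hypothesis to $(\sigma')^-$, and then again to the resulting
descendant. The first application has $\lambda_{i-1}$-loss at most $Bh'+A_{i-1}$. By
Proposition \ref{monotone} it leaves growth at most $(B+1)h'+A_{i-1}$. The two
applications together therefore have $\lambda_{i-1}$-loss at most
$$(B^2+2B)h'+(B+2)A_{i-1}\le 2B^2h'+2BA_{i-1},$$
and they produce a ground set of the required size.

Extend the result to a descendant of $\sigma'$ by taking $u_i=1$. Since
$\lambda_i\le\lambda_{i-1}$, the same estimate holds for its $\lambda_i$-loss. As a
descendant of $\sigma$, it has $\lambda_i$-loss at most
$$10mh+5m+\frac{m}{2}(2h+1)+2B^2(B+4)+2BA_{i-1}\le Bh+3B^3+2BA_{i-1},$$
which equals $Bh+A_i$.
\EOP

\subsection{A first bound}

The following proposition connects systems with amplification. In it, $\ell\ge 2$ is again
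arbitrary.

\begin{prop}\label{start}
Let $\|f\|_\infty=1$ and $i\ge 1$. Put $\beta=p/(i+1)$, $W=\sum_z|f(z)|^\beta$ and
$H=(i+1)\log W$. Let $\sigma$ be the system with function $f$ and measures
$\pi_1=\dots=\pi_i=|f|^\beta/W$.
\begin{enumerate}
\item
$h_{\theta,\lambda}(\sigma)\le H$ for every admissible pair.
\item
Let $0<\lambda\le 1$ and $\Lambda\ge 0$. If a descendant with function $g'$ has
$\lambda$-loss at most $\Lambda$, then
$$\amp(f)\le\amp(g')+2i\ell(\Lambda+H)/\lambda .$$
\end{enumerate}
\end{prop}

\proof
From $K_{\pi,s}\le 1/\pi$ we get $a_s\le W^i|f|^\beta$, so $\sum_za_s(z)\le 2^H$ for all
$s$. This proves (1).

Let the descendant $\sigma'$ in (2) have price $s$. As $p\le 1$, we have
$\val(\sigma')\le\sum_za_s(z)\le 2^H$. The hypothesis
$\lambda s-\log\val(\sigma')\le\Lambda$ now gives both $s\le(\Lambda+H)/\lambda$ and
$\log\|g'\|_\infty\ge-\ell\Lambda/2$. By (\ref{basic}),
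$\|g'\|_*\le 2^{i\ell s}\|f\|_*$. Hence $\amp(f)\le\amp(g')+\ell\Lambda/2+i\ell s$, and
(2) follows.
\EOP

\begin{thm}\label{first}
There is a bound $(16(m+1),\,2^{18}m^4,\,A)$ with $A=O(\nu)$.
\end{thm}

\proof
Let $\|f\|_\infty=1$. For each two members of $\F$ choose an element lying in exactly one
of them, and pass to the trace on the chosen elements. This preserves the values of $f$
and does not decrease $\amp(f)$. So we may assume $|E|\le n^2=2^{2\nu}$.

Form the system of Proposition \ref{start} with $\ell=32$ and $i=m$. Then
$H=(m+1)\log W_k(f)$ for $k=16(m+1)$. Theorem \ref{nest} gives a descendant whose
$\gamma$-loss is at most $BH+A_m$. Because $2^{2^m}\ge 2\nu$, its ground set has at most
$2\nu$ elements, so its function has amplification at most $2\nu$ by (\ref{basic}).
Proposition \ref{start} now gives
$$\amp(f)\le 2\nu+1536\,mB^2\big((B+1)H+A_m\big).$$
The coefficient of $k\log W_k(f)$ is $96mB^2(B+1)\le 2^{18}m^4$. Finally
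$mB^2A_m=2^{O(m\log 2m)}$, whereas $2\nu\ge 2^{2^{m-1}}$ by the choice of $m$. The constant
term is therefore $O(\nu)$.
\EOP

\subsection{Taking square roots}

Theorem \ref{first} already proves Theorem \ref{main} with $m^5$ in place of $\kappa(n)$.
We improve on this by trading $r$ against $k$.

\begin{prop}\label{root}
Let $(k,r,A)$ be a bound with $r\ge 1$. Let $0<\epsilon\le 1/2$ and
$\ell=\lceil 2(1+\epsilon)k\rceil$. Then
$$\big(\ell,\ 56\sqrt{r}/\epsilon,\ A+17\ell r/\epsilon\big)$$
is also a bound.
\end{prop}

\proof
Let $\|f\|_\infty=1$, and form the system of Proposition \ref{start} with this $\ell$ and
with $i=1$. Then $H=2\log W_\ell(f)$. Apply Theorem \ref{reduce} with
$$\theta=1,\qquad\phi=\frac{\ell}{2k},\qquad\lambda=\frac{1}{\sqrt r},\qquad\eta=1,\qquad
D=\frac{2H+1}{\epsilon}.$$
This is allowed, since $1+\epsilon\le\phi\le 2$ and $p\phi=1/k$. Let $g'$ be the function
of the resulting descendant $\sigma'$. The system $(\sigma')^-$ has order zero, so its
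growth is $\phi^{-1}\log W_k(g')$. Thus $\log W_k(g')\le 6\lambda D+6$. Applying the given
bound to $g'$, and using $k\le\ell/2$, we get
$$\amp(g')\le A+3\ell\sqrt r\,D+3\ell r .$$
By Proposition \ref{start}, $\amp(f)$ exceeds $\amp(g')$ by at most
$2\ell\sqrt r\,(5D+H)\le 11\ell\sqrt r\,D$. Hence
$$\amp(f)\le A+3\ell r+\frac{14\ell\sqrt r}{\epsilon}\big(4\log W_\ell(f)+1\big),$$
which implies the assertion.
\EOP

Now we complete the proof of Theorem \ref{main}. Let $r_j=2^{2^j+2j+16}$, so that
$$56\cdot 2^j\sqrt{r_j}\le r_{j-1}\qquad(j\ge 1).$$
Let $q$ be the least positive integer with $2^q\ge 4\log m$. Then $2^q\le 8\log(2m)$ and
$r_q\ge 2^{18}m^4$. By Theorem \ref{first} there is a bound $(16(m+1),r_q,A)$ with
$A=O(\nu)$. Apply Proposition \ref{root} with $r=r_j$ and $\epsilon=2^{-j}$ for
$j=q,q-1,\dots,1$ in turn. We arrive at a bound $(k^*,2^{17},A^*)$.

Step $j$ multiplies $k+1$ by at most $2(1+2^{-j})$, and $\prod_{j\ge 1}(1+2^{-j})<3$.
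Therefore
$$k^*\le 3\cdot 2^q(16m+17)=O(\kappa(n)).$$
The numbers $q$, $2^q$, $r_q$ and $k^*$ are all bounded by a fixed polynomial in $m$. So
is $A^*-A$, and hence $A^*=O(\nu)$. Since $W_{k^*}(f)\le n$, every nonzero $f$ satisfies
$$\amp(f)\le A^*+2^{17}k^*\nu=O(\kappa(n)\log n).$$
\EOP

\subsection{Toward a polynomial bound}

The argument falls short of answering Question \ref{mainq} because each level of Theorem
\ref{nest} has its own measure. In Proposition \ref{start} the exponent $p$ must be shared
among all $m$ of these measures, and this forces $k$ to grow with $n$. We do not see how to
use one measure at several levels, since multiplying by the tests of an inner level need
not preserve the orthogonality arranged at an outer level.

A positive answer to the following question would give a polynomial bound in Theorem
\ref{main}. It would thus settle both Question \ref{mainq} and the conjecture of [KLMY].

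\begin{qn}
Are there absolute constants $k$, $r$ and $c$ such that $(k,r,c\log n)$ is a bound for
every $n$?
\end{qn}

\end{document}
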